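\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1. #2}\ }

\title[The Brezis--Nirenberg problem in low dimensions]{Infinitely many solutions for the local and nonlocal Brezis--Nirenberg problem in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $(-\Delta)^su=\lambda u+|u|^{2^*-2}u$ has sign-changing solutions of arbitrarily large energy in every smooth bounded domain of $\R^N$, $N\ge2$, when $0<s\le1$, $4s\le N<(3+\sqrt5)s$ and $0<\lambda<\lambda_1$. This covers the Laplacian in dimension four and the half-Laplacian in the plane. The proof rests on a finite dimensional reduction which is uniform in the number of bubbles.
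\end{abstract}

\subjclass[2020]{35B33, 35J61, 35R11, 58E05}
\keywords{Brezis--Nirenberg problem, fractional Laplacian, critical exponent, sign-changing solutions}
\maketitle

\section{Introduction}

Struwe's global compactness theorem \cite{Str84}, extended to the spaces $\dot H^s$ by Palatucci and Pisante \cite{PP15}, says that a Palais--Smale sequence for a critical problem splits into a solution and finitely many bubbles. Below the energy of one bubble this gives compactness, and with it the classical existence theorems. At high energy it gives much less, because the sign-changing bubbles are not classified and, for $s\neq1$, bubbles on a half-space have not been excluded. In low dimensions it has long been asked whether the model problem of the theory has infinitely many solutions in a general domain. The purpose of this paper is to give a positive answer in a range which contains the borderline dimension $N=4s$.

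Let $0<s\le1$, $N\ge2$, $N>2s$ and $2^*=2N/(N-2s)$. Let $\Om\subset\R^N$ be a smooth bounded domain, and let $\dot H^s(\Om)$ be the completion of $C_0^\infty(\Om)$ for the norm $\|u\|=\|(-\Delta)^{s/2}u\|_{L^2(\R^N)}$. We denote by $(\cdot,\cdot)$ its scalar product and by $\lambda_1$ the first Dirichlet eigenvalue. The solutions of
\begin{equation}\label{pb}\tag{P$_\lambda$}
(-\Delta)^su=\lambda u+|u|^{2^*-2}u\ \text{ in }\Om,\qquad u\in\dot H^s(\Om),
\end{equation}
are the critical points of
\[
\E(u)=\frac12\|u\|^2-\frac\lambda2\int_\Om u^2-\frac1{2^*}\int_\Om|u|^{2^*}.
\]
For $0<\lambda<\lambda_1$, let $c_\lambda$ be the infimum of $\E$ on the Nehari manifold $\{u\ne0:\E'(u)u=0\}$, and call its minimizers \emph{ground states}. Let $S$ be the energy of the positive bubble on $\R^N$. If $N\ge4s$, then $c_\lambda<S$ for all such $\lambda$, by Brezis and Nirenberg \cite{BN83} for $s=1$ and by Servadei and Valdinoci \cite{SV15} for $s<1$. In any dimension this holds for $\lambda$ close to $\lambda_1$.

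Our main result needs no symmetry, topology or genericity.

\begin{theorem}\label{main}
Let $N<(3+\sqrt5)s$ and $0<\lambda<\lambda_1$. If $N<4s$, assume also that $c_\lambda<S$. Then \eqref{pb} has a sequence of sign-changing solutions $u_n$ with $\E(u_n)\to\infty$, which converges locally uniformly in $\Om$ to a positive ground state.
\end{theorem}

In particular, $-\Delta u=\lambda u+u^3$ in $\Om\subset\R^4$ and $(-\Delta)^{1/2}u=\lambda u+u^3$ in $\Om\subset\R^2$ have infinitely many solutions for every $\lambda\in(0,\lambda_1)$. For the pure critical problem the same proof works in all dimensions.

\begin{theorem}\label{main0}
Let $\lambda=0$, and suppose that \eqref{pb} has a nondegenerate positive solution. Then that solution is the locally uniform limit of sign-changing solutions $u_n$ with $\E(u_n)\to\infty$.
\end{theorem}

For $s=1$ and $N\ge7$, Devillanova and Solimini \cite{DS02} obtained infinitely many solutions from a compactness theorem, and Yan, Yang and Yu \cite{YYY15} did the same for the spectral fractional Laplacian when $N>6s$. That method does not reach lower dimensions. There, the literature provides finitely many solutions in general domains \cite{CW05}, and infinitely many in symmetric ones \cite{FJ87,SWY25}; see the survey \cite{LVWW25}. The solutions closest to ours are those of del Pino, Musso, Pacard and Pistoia \cite{DMPP11} in $\R^N$ and of Guo, Li, Pistoia and Yan \cite{GLPY18} in an annulus. They consist of a positive solution and a large regular polygon of negative bubbles, the number of bubbles serving as a parameter as in \cite{WY10}. In these constructions, symmetry leaves only one or two unknowns.

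Without symmetry we must allow arbitrarily many bubbles in arbitrary position. The tool for this is the following inequality, of the kind studied by Kalton and Verbitsky \cite{KV99}. Let $G$ be the Green operator of $\Om$, and call $a\in\dot H^s(\Om)$ a \emph{potential} if $(a,\varphi)\ge0$ for all $\varphi\ge0$ in $\dot H^s(\Om)$.

\begin{lemma}\label{pot}
If $a$ is a potential and $0\le\xi\le1$ is measurable, then
\[
G\big(\xi a^{2^*-1}\big)\le C(N,s)\Big(\int_\Om\xi a^{2^*}\Big)^{2s/N}a .
\]
\end{lemma}

The proof of the theorems goes as follows. We look for a positive solution minus $k$ bubbles. Lemma \ref{pot} reduces this to a finite dimensional problem, with constants independent of $k$ and with an error at each bubble that is small compared with the interaction of that bubble. We then minimize the maximum of the reduced energy over a family of configurations, in the spirit of Bahri and Coron \cite{BC88}. The domain may be contractible, so we create topology by keeping the bubbles out of a fixed ball. The family lies on curves which sweep out $\partial\Om$, and it is essential by the binary tree argument from Gromov's waist theorem \cite{Gro03,Mem11}. Its energy barrier is of order $k^{1-N}$. A Pohozaev identity shows that this is too little for any bubble to reach the ball, so the constraint is inactive.

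The argument never leaves a neighborhood of sums of standard bubbles. It thus bypasses the question on half-space bubbles raised in \cite{PP15}, without settling it. We do not treat $s>1$, where the maximum principle fails, nor $\lambda\ge\lambda_1$. The bound $N<(3+\sqrt5)s$ is used only in \eqref{lam} below.

\section{Proof of the multiplicity results}

We first fix the notation and collect some known facts. Put
\[
\alpha=N-2s,\quad p=2^*-1,\quad f(t)=|t|^{p-1}t,\quad \omega=\min\{1,p-1\}.
\]
Let $d(x)=\operatorname{dist}(x,\partial\Om)$ and $L^\infty_d=d^sL^\infty(\Om)$. The Green function is $G(x,y)=\Gamma(x-y)-H(x,y)$, with $\Gamma(x)=c|x|^{-\alpha}$. By \cite{Zha86,CS98},
\begin{equation}\label{G1}
G(x,y)\asymp|x-y|^{-\alpha}\min\Big\{1,\frac{d(x)}{|x-y|}\Big\}^s\min\Big\{1,\frac{d(y)}{|x-y|}\Big\}^s .
\end{equation}
By interior estimates, each derivative in $x$ costs a factor $C/\min\{d(x),|x-y|\}$, and likewise in $y$. For $|x-y|\le d(x)/2$ we have $H\asymp d(x)^{-\alpha}$, and each derivative of $H$ costs $C/d(x)$. Writing $G_m$ for the kernel of the $m$-th power of $G$, we get from \eqref{G1}
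\begin{equation}\label{G2}
\begin{gathered}
c\,d(x)^sd(y)^s\le G(x,y)\le Cd(x)^s|x-y|^{s-N},\\
G_2\le CG,\qquad G_m(x,y)\le Cd(x)^sd(y)^s\ \text{ for large }m.
\end{gathered}
\end{equation}
So $G$ maps $L^r$ to $L^\infty_d$ for $r>N/s$. For bounded $g$, the quotient $Gg/d^s$ is H\"older continuous in $\overline\Om$ \cite{ROS14}, and $G:L^\infty\to L^\infty_d$ is compact.

We need two blow-up facts. Let $d(x_n)\to0$ and rescale by $d(x_n)$ around $x_n$, so that $\Om$ tends to a half-space with height function $t$.

(B1) $G$ (off the diagonal) and $H$ converge in $C^1_{\rm loc}$ to the half-space functions, for which $H_+(x,x)=ct^{-\alpha}$ and
\[
G_+(x,x')=c|x-x'|^{-\alpha}\int_0^{4tt'/|x-x'|^2}r^{s-1}(1+r)^{-N/2}\,dr .
\]
This follows by comparison with inner and outer tangent balls.

(B2) If $|y_n-x_n|/d(x_n)\to\infty$, then $G(\cdot,y_n)/G(x_n,y_n)\to t^s$ in $C^1_{\rm loc}$. Indeed, by \eqref{G1} the tails are negligible, and any limit is $s$-harmonic in the half-space and comparable to $t_+^s$. It equals $t_+^s$ by the boundary Harnack principle \cite{Bog97}.

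Finally, let $U=c(1+|x|^2)^{-\alpha/2}$ be the bubble, so that $(-\Delta)^sU=U^p$ in $\R^N$. It is nondegenerate: the solutions of the linearized equation with $|\psi|\le CU$ are generated by translations and dilations \cite{BE91,DDS13}.

\subsection{Proof of Theorems \ref{main} and \ref{main0}}
We treat the two theorems together, in eleven steps. Constants never depend on the number $k$ of bubbles, unless this is indicated.

\step{1}{Lemma \ref{pot} holds.}
Since $s\le1$, the minimum of two potentials is a potential. Let $\psi=G\varphi$, with $\varphi\ge0$ bounded. For $t>0$, the potential $y=\min\{a,\psi/t\}$ satisfies $\|y\|^2\le(y,a)\le(\psi,a)/t$, and it equals $a$ where $\psi\ge ta$. By the Sobolev inequality,
\[
\int_{\{ta\le\psi<2ta\}}a^p\psi\le2t\int y^{p+1}\le Ct^{\frac{1-p}2}(a,\psi)^{\frac{p+1}2}.
\]
Put $M=\int\xi a^{p+1}$ and sum over $t=2^nt_0$, $n\ge0$. This gives
\[
\int\xi a^p\psi\le t_0M+Ct_0^{\frac{1-p}2}(a,\psi)^{\frac{p+1}2}.
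\]
For $t_0=(a,\psi)M^{-2/(p+1)}$ we obtain $\int\varphi\,G(\xi a^p)\le CM^{2s/N}\int\varphi a$, and $\varphi$ is arbitrary.

\step{2}{The ground states lie in a finite dimensional manifold.}
In the case of Theorem \ref{main}, let $\mathcal K$ be the set of positive ground states and $c_*=c_\lambda$. By the Sobolev inequality, each bubble in \cite[Theorem 1.1]{PP15} has energy at least $S$. So the Palais--Smale condition holds at the level $c_*$, and $\mathcal K$ is nonempty and compact. By the Brezis--Kato argument and \eqref{G2}, it is compact in $L^\infty_d$, and its elements are comparable to $d^s$.

Let $E$ be spanned by so many Dirichlet eigenfunctions that $\E''(b)$ is positive definite on $E^\perp$ for all $b$ near $\mathcal K$. Let $\Pi$ be the $L^2$ projection on $E$, and put $E_b=\{\zeta\in E:\int\zeta b=0\}$. Let $\mathcal B$ be the set of those $b$ in a small $L^\infty_d$-neighborhood of $\mathcal K$ for which
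\[
r_b:=(-\Delta)^sb-\lambda b-f(b)\in E_b .
\]
Then $\mathcal B$ lies in the Nehari manifold, so $\E\ge c_*$ on $\mathcal B$, with equality only on $\mathcal K$.

The annihilator of $E_b$ is $E^\perp\oplus\R b$. The form $\E''(b)$ is nondegenerate there, being positive on a hyperplane and negative on $b$. The map $b\mapsto b^p$ is analytic near $\mathcal K$, from $L^\infty_d$ to $L^\infty$. Hence $\mathcal B$ is an analytic manifold, locally parametrized by $v=\Pi b/\|\Pi b\|_{L^2}$, and $\E$ is analytic on it. By the \L ojasiewicz inequality, $\mathcal K$ has a compact neighborhood $\mathcal B_0\subset\mathcal B$ containing no other solution. The minimum of $\E$ on $\partial\mathcal B_0$ is larger than $c_*$.

In the case of Theorem \ref{main0}, let $b$ be the given solution, and take $\mathcal K=\mathcal B_0=\{b\}$, $E_b=\{0\}$, $c_*=\E(b)$. In both cases interior estimates give $|\nabla b|\le Cd^{s-1}$, with the corresponding scaled H\"older bound for $\nabla b$. The same holds for the eigenfunctions.

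\step{3}{The basic estimates are uniform in the number of bubbles.}
A \emph{configuration} is a $k$-tuple $z=(\mu_i,x_i)_{i=1}^k$ with $\mu_i>0$ and $x_i\in\Om$. Put $d_i=d(x_i)$ and
\begin{gather*}
U_i=\mu_i^{-\alpha/2}U\Big(\frac{\cdot-x_i}{\mu_i}\Big),\qquad \nu_i=U_i^p,\qquad V_i=G\nu_i,\qquad h_i=U_i-V_i,\\
q_i=\int_{\R^N}\nu_i=c\mu_i^{\alpha/2},\qquad D_i=q_i\partial_{q_i}=\tfrac2\alpha\mu_i\partial_{\mu_i}.
\end{gather*}
We call $q_i$ the \emph{charge} and $B(x_i,\mu_i)$ the \emph{core} of the $i$-th bubble. Let $V_0\asymp d^s$ be the first eigenfunction and $\nu_0=\lambda_1V_0$. The interactions are
\[
\Lambda_i=(V_0,V_i),\quad \Lambda^b_i=(b,V_i),\quad P_i=\int_{\R^N}\nu_ih_i=\|U\|^2-\|V_i\|^2,\quad Q_{ij}=(V_i,V_j).
\]
Put $Q_i=\sum_{j\ge1,\,j\ne i}Q_{ij}$, and let $\Lambda,\Lambda^b,P,Q$ be the sums over $i\ge1$. Set
\[
\eps_i=\Lambda_i+P_i+Q_i\ \ (i\ge1),\qquad \eps_0=\Lambda,\qquad \Xi=\Lambda+P+Q.
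\]
\emph{We always assume that $\Xi$ is small. We write $\delta$ for any quantity $C\Xi^\vartheta$, with $C,\vartheta>0$ independent of $k$.}

Since $P_i\ge\int_{\R^N\setminus\Om}U_i^{p+1}$, we have $\mu_i\le\delta d_i$. The maximum principle and interior estimates give
\begin{equation}\label{one}
\begin{gathered}
|D_ih_i|\le h_i\le Cq_id_i^{-\alpha},\qquad |D_iV_i|\le CV_i,\\
|\nabla V_i(x)|\le\frac{CV_i(x)}{\min\{d(x),\mu_i+|x-x_i|\}}.
\end{gathered}
\end{equation}
Moreover, for $1\le L\le d_i/\mu_i$,
\begin{equation}\label{tail}
V_i\asymp q_i\min\{G(\cdot,x_i),\mu_i^{-\alpha}\},\qquad G\big(\nu_i1_{\{|x-x_i|>L\mu_i\}}\big)\le CL^{-2s}V_i .
\end{equation}
For the part of $\nu_i$ in $B(x_i,d_i/2)$, where $V_i\asymp U_i$, this follows from \eqref{G1} and Lemma \ref{pot}. For the rest, use $\nu_i\le Cq_i\mu_i^{2s}|y-x_i|^{-N-2s}$ and sum over dyadic $r\ge d_i/2$ the following consequence of \eqref{G1}:
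\[
\int_{r\le|y-x_i|\le2r}G(x,y)\,dy\le Cr^N(r/d_i)^s\min\{G(x,x_i),d_i^{-\alpha}\}.
\]

Suppose that $\psi$ is comparable to a potential and that $|\nabla\psi|\le C\psi/(L\mu_i)$ in $B(x_i,L\mu_i/2)$. Cutting at the radius $\sqrt L\mu_i$ and using \eqref{tail}, we find that
\begin{equation}\label{avg}
\int\nu_i\psi\ \text{ and }\ \int(D_i\nu_i)\psi\ \text{ both equal }\ (1+O(L^{-\vartheta}))\,q_i\psi(x_i).
\end{equation}
In the same way $P_i$ and $\frac12D_iP_i$ both equal $(1+O(\delta))q_i^2H(x_i,x_i)$. Thus
\begin{equation}\label{sizes}
\Lambda_i\asymp\Lambda_i^b\asymp q_id_i^s,\qquad P_i\asymp q_i^2d_i^{-\alpha},\qquad \Lambda_i^2\asymp d_i^NP_i .
\end{equation}

Now put $\sigma=\sum_{i\ge1}V_i$, $T=V_0+\sigma$, $W_0=-b$, $W_i=V_i$ and $W=\sigma-b$. For $0\le j\le k$ let
\[
A_j=\{V_j>T/2\},\qquad \xi_jV_j=\min\{V_j,T-V_j\},\qquad \Theta=\sum_{j}\xi_jV_j.
\]
Let $\rho_0=\xi_0V_0^p$, and $\rho_i=\xi_iV_i^p+\nu_i-V_i^p$ for $i\ge1$. The sets $A_j$ are disjoint, and $\Theta=T$ outside their union. The function $\Theta$ is a potential, $\Theta\le2(T-V_j)$, and $(T-V_j,V_j)\le\eps_j$. Hence $\|\Theta\|^2\le(\Theta,T)\le4\Xi$. Also $\int\xi_jV_j^{p+1}\le C\eps_j$, because $V_j^p\le C\nu_j$. Lemma \ref{pot}, together with \eqref{one} and \eqref{tail} for the term $\nu_i-V_i^p\le p\nu_ih_i/U_i$, gives
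\begin{equation}\label{rho}
G(\xi_j^\omega V_j^p+\rho_j)\le\delta V_j,\qquad \int\rho_jV_j\le C\eps_j,\qquad G(\Theta^p)\le\delta\Theta .
\end{equation}
Arguing separately on each $A_j$ and outside their union, we get
\begin{equation}\label{err}
\Big|f(W)-\sum_jf(W_j)\Big|\le C\sum_j\rho_j+C\Theta^p,\qquad T^p\le C\sum_j\nu_j+\Theta^p.
\end{equation}
So $G(T^p)\le CT$. Omitting $V_0$ from the construction gives $G(\sigma^p)\le C\sigma$.

The linear term obeys
\begin{equation}\label{lam}
G\sigma\le\delta T,\qquad \lambda\int\sigma V_i\le\delta\eps_i\quad(i\ge1).
\end{equation}
For the first bound, write $\sigma\le M^{1-p}T^p+\min\{\sigma,M\}$. Since $\int\sigma d^s\le C\Lambda$, the last term has $L^r$ norm at most $CM\Lambda^\vartheta$, and we take $M=\Xi^{-\vartheta/2}$. Applying this bound without the $i$-th bubble and integrating against $\nu_i$, we get $\int(\sigma-V_i)V_i\le\delta\eps_i$. Finally, by \eqref{tail},
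\[
\int V_i^2\le Cd_i^{2s}\big(P_i+P_i^{2s/\alpha}\big)|\log P_i| .
\]
By \eqref{sizes}, $d_i^{2s}P_i^e\le C\eps_i^{e+2s/N}$ for $e\ge2s/N$. Now $2s/\alpha+2s/N>1$ exactly when $N<(3+\sqrt5)s$, and \eqref{lam} follows. If $\lambda=0$ no restriction is needed.

\step{4}{The problem reduces to finitely many variables.}
Let $\zeta_{0a}$ be an $L^2$-orthonormal basis of $E_b$. For $i\ge1$ and $0\le a\le N$, let $\zeta_{ia}=\mu_i^{-(N+2s)/2}\zeta_a((\cdot-x_i)/\mu_i)$. Here the $\zeta_a\in C_0^\infty(B_1)$ are fixed so that $\{\zeta_{ia}\}_a$ is $L^2$-dual to $\{D_iU_i,\ \mu_i\nabla_{x_i}U_i\}$. Note that $|\zeta_{ja}|\le C\nu_j$. For $b\in\mathcal B_0$ consider the problem
\begin{equation}\label{proj}
\begin{gathered}
(-\Delta)^su=\lambda u+f(u)-r_b+\sum_{j,a}c_{ja}\zeta_{ja},\\
\int\zeta_{0a}u=0,\qquad\int\zeta_{ia}(u-U_i)=0\quad(i\ge1).
\end{gathered}
\end{equation}
We claim that it has a unique solution $u=W+\phi$ with $\|\phi/T\|_\infty$ below a fixed small constant, and that
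\begin{equation}\label{sup}
|\phi|\le\delta T,\qquad |c_{ja}|\le\delta .
\end{equation}

Let $\mathcal V=\lambda+f'(W)$. We first prove that the linear problem
\begin{equation}\label{lin}
\phi=G\Big(\mathcal V\phi+\sum c_{ja}\zeta_{ja}\Big)+h,\qquad\int\zeta_{ja}\phi=t_{ja}
\end{equation}
is uniquely solvable, with
\[
\|\phi/T\|_\infty+\max|c_{ja}|\le C\big(\|h/T\|_\infty+\max|t_{ja}|\big).
\]
The problem is Fredholm of index zero, so the estimate suffices. If it fails, there is a sequence along which $\Xi\to0$, the left side is $1$, and the right side tends to $0$.

Put $\mathcal V_0=\lambda+f'(b)$ and $\mathcal V_i=f'(V_i)$. Then
\[
\Big|\mathcal V\phi-\sum_j1_{A_j}\mathcal V_j\phi\Big|\le C\Big(\sum_j\xi_j^\omega V_j^p+\Theta^p+\sigma\Big).
\]
By \eqref{rho} and \eqref{lam}, $\phi=\sum_j\phi_j+o(T)$, where
\[
\phi_j=G\Big(1_{A_j}\mathcal V_j\phi+\sum_ac_{ja}\zeta_{ja}\Big),\qquad|\phi_j|\le CV_j .
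\]
Take any sequence of indices $j$. We have $\int\nu_j|\phi-\phi_j|\le C\eps_j+o(1)\to0$. Suppose $j\ge1$, and rescale $U_j$ to $U$. Along a subsequence $\phi_j$ converges locally uniformly, and $\phi$ locally in measure, to a function $\psi$ with
\[
|\psi|\le CU,\qquad(-\Delta)^s\psi=pU^{p-1}\psi+\sum_ac_a\zeta_a,\qquad\int\zeta_a\psi=0 .
\]
Testing with the derivatives of $U$ gives $c_a=0$, and nondegeneracy gives $\psi=0$. For $j=0$ the same conclusion follows from Step 2. Thus $1_{A_j}|\phi|/V_j\le2$ tends to zero in $L^1(V_j^{p+1}dx)$. By Lemma \ref{pot} for $j\ge1$, and by \eqref{G2} for $j=0$, we get $\phi_j=o(V_j)$ and $c_{ja}=o(1)$, uniformly in $j$. Hence $\phi=o(T)$, a contradiction.

The same proof applies to a single index $j$, with $\mathcal V_j$ and $V_j$ in place of $\mathcal V$ and $T$.

Now \eqref{proj} is \eqref{lin} with $t_{ja}=O(\eps_j)$ and
\[
h=G\Big(\lambda\sigma+f(W)+f(b)-\sum_{i\ge1}\nu_i\Big)+G\big(f(W+\phi)-f(W)-f'(W)\phi\big).
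\]
The first term is $O(\delta T)$, by Step 3. Since $G(T^p)\le CT$, the second has Lipschitz constant $Cr^\omega$ on the ball $\|\phi/T\|_\infty\le r$. The contraction principle proves the claim.

By the implicit function theorem, the \emph{reduced energy}
\[
F(b,z)=\E(u)-c_*-kS
\]
is $C^1$. It is symmetric in the bubbles. The numbers $\int\zeta_{ia}U_i$ do not depend on $z$, so differentiating the constraints gives
\begin{equation}\label{dF}
\partial_{z_i}F=-\sum_ac_{ia}\int u\,\partial_{z_i}\zeta_{ia}.
\end{equation}
Put $e=\sum_ac_{0a}\zeta_{0a}-r_b\in E_b$. Since $\Pi u=tv$ with $t\ne0$, a variation $\dot v\in E_b$ gives $\dot F=t\int e\dot v$. Hence $\partial_bF=0$ implies $e=0$.

\step{5}{The error at each bubble is small compared with its own interaction.}
We prove that, for $j\ge0$ and $i\ge1$,
\begin{gather}
\int\nu_j|\phi|+\sum_a|c_{ja}|\le C\eps_j,\label{loc}\\
D_iF=\Lambda_i^b+P_i-\sum_{l\ge1,\,l\ne i}\int(D_i\nu_i)V_l+O(\delta\eps_i),\label{DF}\\
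F=\E(b)-c_*+\Lambda^b+\tfrac12(P-Q)+O(\delta\Xi).\label{F}
\end{gather}

For $i\ge1$ write the equation as
\begin{equation}\label{eqi}
\big((-\Delta)^s-\mathcal V_i\big)\phi=f'(W_i)(W-W_i)-(\nu_i-V_i^p)+\sum_ac_{ia}\zeta_{ia}+\mathcal R_i .
\end{equation}
For $i=0$ do the same, with $\lambda\sigma$ in place of $-(\nu_i-V_i^p)$. Expand $f(u)$ to first order around $W_i$ on $A_i$, and use \eqref{err} and \eqref{sup} elsewhere. The result is
\begin{multline*}
|\mathcal R_i|\le CV_i^{p-1}\big[(\xi_i^\omega+\delta)(T-V_i)+\delta|\phi|\big]\\
+C\sum_{j\ne i}(\rho_j+\delta\nu_j)+C\Theta^p+C\lambda(\sigma+\delta V_0),
\end{multline*}
where the last term is absent for $i=0$. By \eqref{rho}, \eqref{lam} and the symmetry of $G$,
\[
\int|\mathcal R_i|V_i\le\delta\eps_i+\delta\int\nu_i|\phi| .
\]
The first two terms on the right of \eqref{eqi} have $L^1(V_i\,dx)$ norm $O(\eps_i)$. Test \eqref{eqi} with the solution of \eqref{lin} for the single index $i$, with $h=G(\nu_i\operatorname{sign}\phi)$ and $t=0$. That solution is $O(V_i)$, and $\int\zeta_{ia}\phi=O(\eps_i)$. We obtain $\int\nu_i|\phi|\le C\eps_i$. Taking instead $h=0$ and $t$ a unit vector bounds $c_{ia}$. This proves \eqref{loc}.

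By \eqref{loc}, the matrix in \eqref{dF}, taken with respect to $D_i$ and $\mu_i\nabla_{x_i}$, is the identity up to $O(\eps_i)$. So $D_iF=c_{i0}+O(\eps_i^2)$, and $\partial_{z_i}F=0$ implies that all $c_{ia}$ vanish.

Next test \eqref{eqi} with $D_iV_i$. Since $|f'(V_i)D_iV_i-D_i\nu_i|\le C\nu_i(h_i/U_i)^\omega$, we get
\begin{multline*}
c_{i0}=\int_\Om(D_i\nu_i)(h_i-W+V_i)+O(\delta\eps_i)\\
+O\Big(\int\nu_i(h_i/U_i)^\omega\big(h_i+T-V_i+|\phi|\big)\Big).
\end{multline*}
In the last integral, $h_i$ and $T-V_i$ contribute $O(\delta\eps_i)$, by \eqref{one} and \eqref{tail}. For the term with $\phi$, let $\delta_1$ be the constant in \eqref{sup}. Where $h_i\le\sqrt{\delta_1}U_i$, use \eqref{loc}. Elsewhere $|\phi|\le\delta_1(T-V_i)+\sqrt{\delta_1}h_i$. So this term is also $O(\delta\eps_i)$. As $\int_\Om(D_i\nu_i)h_i=(1+O(\delta))P_i$, formula \eqref{DF} follows from \eqref{avg}.

For the energy we use the pointwise bound
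\[
\Big|\frac{|W|^{p+1}-\sum_j|W_j|^{p+1}}{p+1}-\sum_jf(W_j)(W-W_j)\Big|\le C\sum_j\rho_j(T-V_j)+C\Theta^{p+1}.
\]
The right side has integral $O(\delta\Xi)$, by \eqref{rho}. We also have
\[
\int V_i^{p+1}=\int U^{p+1}-(p+1+O(\delta))P_i,\qquad
\int V_i^p(W-V_i)=Q_i-\Lambda_i^b+O(\delta\eps_i).
\]
Together with \eqref{lam}, these give
\[
\E(W)=\E(b)+kS+\tfrac12(P-Q)+\int(\lambda b+f(b))\sigma+O(\delta\Xi).
\]
Finally,
\[
\E(u)-\E(W)=\tfrac12\big(\E'(u)+\E'(W)\big)\phi+O\Big(\int T^{p-1}\phi^2\Big).
\]
By \eqref{rho}--\eqref{lam}, \eqref{sup} and \eqref{loc}, this equals $-\int r_b\phi+O(\delta\Xi)$. The constraint gives $-\int r_b\phi=\int r_b\sigma$, and \eqref{F} follows.

\step{6}{The motion of the bubbles obeys a Pohozaev identity.}
Put $w=u+b=\sigma+\phi$ and
\[
g=(-\Delta)^sw=\lambda w+f(u)+f(b)+\sum c_{ja}\zeta_{ja}.
\]
We first note that
\begin{equation}\label{w}
|w|\le G|g|\le C\sigma .
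\end{equation}
Indeed, \eqref{sup} gives $|w|^p\le C(\sigma^p+|w|)$. Also $|c_{0a}|V_0\le C\Lambda V_0\le C\sigma$, by \eqref{loc} and \eqref{G2}. Hence $G|g|\le C(\sigma+G|w|)$. We iterate this, using \eqref{G2} and $\int V_0|w|\le C\Lambda$.

Let $X$ be a Lipschitz vector field with $|DX|\le C$, supported in a ball $B(x_*,d(x_*)/4)$. Suppose that $X(x)=\chi_ix+\mathrm{const}$ on each core, for some numbers $\chi_i$. Put
\begin{gather*}
\mathcal L\psi=X\cdot\nabla\psi+\frac{\operatorname{div}X}{p+1}\psi,\qquad K=(\mathcal L_x+\mathcal L_y)G(x,y),\\
F_X=\sum_i\Big(X(x_i)\cdot\nabla_{x_i}F+\frac\alpha2\chi_iD_iF\Big).
\end{gather*}
The contribution of $\Gamma$ to $K$ is
\[
(X(x)-X(y))\cdot\nabla\Gamma(x-y)+\frac\alpha{2N}\big(\operatorname{div}X(x)+\operatorname{div}X(y)\big)\Gamma(x-y).
\]
Therefore $|K|\le CG$. Moreover $|K|\le Cd(x_*)^{-\alpha}$ when $X$ has the same form $\chi x+\mathrm{const}$ near both points. We claim that
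\begin{equation}\label{poh}
F_X=\int g\,\mathcal Lb-\frac12\iint K(x,y)g(x)g(y)+O\Big(\int_{\operatorname{supp}X}\sigma(V_0+\lambda\sigma)\Big).
\end{equation}

The function $w=Gg$ is $C^1$ in $\Om$. Mollifying $\Gamma$ and symmetrizing, we get $\int g\,\mathcal Lw=\frac12\iint Kgg$. By \eqref{dF}, $F_X=-\sum_{i\ge1,a}c_{ia}\int\zeta_{ia}\mathcal Lu$. Integration by parts gives
\begin{gather*}
\int f(u)\mathcal Lu=\int f(b)\mathcal Lb=0,\qquad\int f(b)\mathcal Lw=-\int f'(b)w\,\mathcal Lb,\\
\int w\,\mathcal Lw=-\frac sN\int w^2\operatorname{div}X .
\end{gather*}
Insert these in $\int g\,\mathcal Lw=\int g\,\mathcal Lb+\int g\,\mathcal Lu$. The remaining terms are absorbed in the error, by \eqref{w}, $|\mathcal Lb|\le CV_0$ and $|c_{0a}|\le C\Lambda$. This proves \eqref{poh}.

\step{7}{Balanced configurations contain no towers.}
Fix a ball $B(o,R)$ with $B(o,2R)\subset\Om$. We call $(b,z)$ \emph{balanced} if $|x_i-o|\ge R$ for all $i$ and
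\begin{equation}\label{bal}
d_zF+\tau\,d\Xi=\sum_i\kappa_i\,d\log q_i+\sum_i\kappa_i'\,d|x_i-o|,
\end{equation}
where $0\le\tau\le\Xi^{s/(4N)}$, $\kappa_i\ge0$, $\kappa_i'\ge0$, and $\kappa_i'=0$ unless $|x_i-o|=R$. Since $|D_i\Xi|\le C\eps_i$, we then have $D_iF=\kappa_i+O(\delta\eps_i)$.

Let $L=\Xi^{-1/(2\alpha)}$, so that $L\mu_i\le\delta d_i$. Say that $j$ \emph{lies over} $i$ if $j\ne i$, $\mu_j\le\mu_i$ and $|x_i-x_j|\le L\mu_i$. In that case $d_j\asymp d_i$ and $Q_{ij}\ge cL^{-\alpha}q_j/q_i$. By \eqref{sizes} this implies
\[
\mu_j\le CL^{-2}\mu_i,\qquad \Lambda_j+P_j\le C\,\Xi\,q_j/q_i\le\delta Q_j .
\]
Suppose that such pairs exist, and take one with the least $\mu_j$. Then $\mu_l+|x_l-x_j|\ge L\mu_j$ for all $l\ne j$. Otherwise either $l$ would lie over $j$, against minimality, or $j$ would lie over $l$ with $\mu_l<L\mu_j$. So \eqref{avg} applies to every term of \eqref{DF}, and it gives $D_jF\le-\eps_j/2$. This contradicts $\kappa_j\ge0$.

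Thus $|x_i-x_j|>L\max\{\mu_i,\mu_j\}$ for all $i\ne j$. By \eqref{avg} and \eqref{DF},
\begin{equation}\label{amp}
\begin{gathered}
Q_{ij}=(1+O(\delta))\,q_iq_jG(x_i,x_j),\\
0\le\kappa_i=\Lambda_i^b+P_i-Q_i+O(\delta\eps_i).
\end{gathered}
\end{equation}
In particular $\eps_i\le C(\Lambda_i+P_i)$. Summing \eqref{amp} and using \eqref{F}, we get
\begin{equation}\label{low}
F\ge c\Lambda-\delta\Xi .
\end{equation}
The cores are disjoint. On the $i$-th core $T=(1+O(\delta))V_i$, hence $g=(1+O(\delta))\nu_i$. By \eqref{tail} and \eqref{w}, it follows that $G|g|\asymp\sigma$.

\step{8}{Let $0<\gamma<1$. If $(b,z)$ is balanced and $\Xi$ is small in terms of $\gamma$, then}
\begin{equation}\label{ridge}
\Xi\le C_\gamma k^\gamma\Lambda^{1-\gamma}.
\end{equation}
We have to control the bubbles for which $P_i$ is not dominated by $\Lambda_i$. Fix $a>0$, on which the constants may now depend, and call $i$ \emph{large} if $P_i\ge a\Lambda_i$. Then $\eps_i\le CP_i$ and $d_i^N\le C\Xi$. In particular $\kappa_i'=0$.

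A large bubble is isolated. Indeed, suppose that $|x_i-x_j|\le\varrho d_i$ with $\varrho\le1/2$. Then $Q_{ij}\ge cq_iq_j(\varrho d_i)^{-\alpha}$. The bound $Q_{ij}\le CP_i$ gives $q_j\le Cq_i$, and then
\[
Q_{ij}\le C(\Lambda_j+P_j)\le Cq_iq_jd_i^{-\alpha}.
\]
So $\varrho\ge c$.

Next we show that, for large $i$,
\begin{multline}\label{force}
\nabla_{x_i}F=q_i\nabla b(x_i)+q_i^2\nabla_xH(x_i,x_i)\\
-q_i\sum_{j\ne i}q_j\nabla_xG(x_i,x_j)+O(\delta P_i/d_i),
\end{multline}
where $\nabla_x$ acts on the first variable. Choose $r\asymp d_i$ such that $B(x_i,8r)\subset\Om$ contains no other center. By \eqref{one}, $T-V_i\le Cq_id_i^{-\alpha}$ on $B(x_i,4r)$. Apply \eqref{poh} to a field which is constant of length $d_i$ on $B(x_i,r)$ and vanishes outside $B(x_i,2r)$. By \eqref{lam}, the error term is at most $Cd_i^{2s}\Lambda_i+\delta\eps_i\le\delta P_i$.

Let $g_1,g_2\ge0$ satisfy $Gg_1,Gg_2\le T$. Then $Gg_m\le Cq_id_i^{-\alpha}$ for $r/2\le|x-x_i|\le2r$, and so $\int_{B(x_i,2r)}g_m\le Cq_i$. For $|x-x_i|<r/2$ we have $|K(x,y)|\le CG(\bar x,y)$, where $\bar x$ is any point with $|\bar x-x_i|=r/2$. It follows that $\iint|K|g_1g_2\le CP_i$. On the other hand, by Step 3 and \eqref{sup},
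\[
g=\sum_{j\ge1}\nu_j1_{B(x_j,\sqrt L\mu_j)}+g',\qquad G|g'|\le\delta T .
\]
So $g'$ contributes $O(\delta P_i)$ to \eqref{poh}. By the derivative bounds for $G$, $H$ and $b$, the other terms may be replaced by the point masses $q_j\delta_{x_j}$, with the same error. This gives \eqref{force}.

Isolation also gives $d_i|\nabla_{x_i}\Xi|\le C\eps_i$. To see this, differentiate $\nu_i$ in the integrals defining $\Lambda_i,P_i,Q_{ij}$ and integrate by parts in $B(x_i,r)$. So \eqref{bal} implies $d_i\nabla_{x_i}F=O(\delta P_i)$.

Now take $a=1$, and put
\[
a_{ij}=\frac\alpha2+d_i\nabla d(x_i)\cdot\nabla_x\log G(x_i,x_j).
\]
These numbers are bounded when $i$ is large. Multiply \eqref{force} by $d_i\nabla d(x_i)$ and add $\alpha/2$ times the second equation of \eqref{amp}. By (B1), the terms with $P_i$ cancel to leading order. Hence, uniformly as $\Xi\to0$,
\begin{equation}\label{row}
\frac\alpha2\kappa_i+\sum_ja_{ij}Q_{ij}\le C\Lambda_i+o(P_i)\qquad(i\text{ large}).
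\end{equation}
By (B2), $a_{ij}\to N/2$ when $|x_i-x_j|/d_i\to\infty$. If this ratio is bounded, then $d_j\le Cd_i$. Therefore
\begin{equation}\label{pair1}
d_i^{-\gamma}a_{ij}\ge cd_i^{-\gamma}-Cd_j^{-\gamma}\qquad(i\text{ large}).
\end{equation}
If both $i$ and $j$ are large, we claim the stronger bound
\begin{equation}\label{pair2}
d_i^{-\gamma}a_{ij}+d_j^{-\gamma}a_{ji}\ge c_\gamma\big(d_i^{-\gamma}+d_j^{-\gamma}\big).
\end{equation}

It suffices to check this along sequences with $\Xi\to0$ and $d_i\le d_j$. If $|x_i-x_j|/d_j\to\infty$, both coefficients tend to $N/2$. If $d_i/d_j\to0$, then $a_{ij}\to N/2$ by the isolation of $j$, and the second term is negligible. In the remaining case we use (B1). In the half-space, $(tt')^{\alpha/2}G_+$ is a function of $\varpi=|x-x'|^2/(tt')$ with negative derivative. The left side of \eqref{pair2} becomes its logarithmic derivative along $t^{1-\gamma}\partial_t+t'^{1-\gamma}\partial_{t'}$. Along this field, the derivative of $\log\varpi$ is at most
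\[
2\,\frac{t^{1-\gamma}-t'^{1-\gamma}}{t-t'}-t^{-\gamma}-t'^{-\gamma}\le-\gamma\big(t^{-\gamma}+t'^{-\gamma}\big),
\]
by the convexity of $t^{-\gamma}$. This proves \eqref{pair2}.

Multiply \eqref{row} by $d_i^{-\gamma}$ and sum over the large indices. Use \eqref{pair2} for pairs of large indices. For the other pairs use \eqref{pair1}, noting that $Q_j\le C\Lambda_j$ if $j$ is not large. We obtain
\[
c_\gamma\sum_{i\text{ large}}d_i^{-\gamma}(\kappa_i+Q_i)\le C\sum_jd_j^{-\gamma}\Lambda_j+o(1)\sum_{i\text{ large}}d_i^{-\gamma}P_i .
\]
By \eqref{amp}, $P_i\le2(\kappa_i+Q_i)$, so the last term is absorbed. Thus $\Xi\le C_\gamma\sum_jd_j^{-\gamma}\Lambda_j$. Finally $\Lambda_j\le d_j$ by \eqref{sizes}, and H\"older's inequality gives \eqref{ridge}.

\step{9}{Stationary configurations lie near the boundary and have many bubbles.}
Call a balanced configuration \emph{stationary} if $\tau=0$ and all $\kappa_i=0$. Put $\Upsilon_k=1+\int_{1/k}^1t^{-\alpha}dt$. We claim that a stationary configuration with at most $k$ bubbles satisfies, for every $i$,
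\begin{equation}\label{cluster}
\sigma\ge c\,d_i^s/\Upsilon_k\ \text{ on }B(x_i,d_i/2),\qquad\text{and hence}\qquad d_i^{N+2s}\le C\Upsilon_k\Lambda .
\end{equation}
The idea is that a small cluster of bubbles would lower the energy by contracting.

Write $d=d_i$ and $B_r=B(x_i,r)$. For $r\le d/8$ put
\[
M(r)=\int_{B_r}|g|,\qquad\Phi(r)=\int\min\{G(x_i,y),\Gamma(r)\}\,|g(y)|\,dy .
\]
Since $G|g|\asymp\sigma$, both the infimum and the mean of $\sigma$ on $B_{4r}$ are comparable to $\Phi(r)$. Also $\int_{B_{4r}}|g|\le Cr^\alpha\Phi(r)$. Let $\varrho>0$ be a small constant, and put $t_0=\varrho^2d^s/\Upsilon_k$. We show that $\Phi(d/8)\le\varrho^Nt_0$ is impossible.

Suppose that it holds. As $\Phi(\mu_i)$ is large, $\Phi(r_0)=t_0$ for some $r_0>\mu_i$. Let $r$ maximize $M(r)r^{-\alpha-s}$ on $[r_0,d/8]$. Since
\[
t_0/2\le\Phi(r_0)-\Phi(d/8)\le C\int_{r_0}^{d/8}M(t)t^{-\alpha-1}dt,
\]
the maximum is at least $ct_0d^{-s}$. On $[\varrho d,d/8]$ the function is at most $C\varrho^st_0d^{-s}$. Hence
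\[
r<\varrho d,\qquad M(4r)\le CM(r),\qquad\Phi(r)\le t_0,\qquad M(r)\ge ct_0r^{\alpha}(r/d)^s .
\]
In particular,
\begin{equation}\label{small}
\int_{B_{2r}}\sigma\le Ct_0r^N\le C\varrho^sM(r).
\end{equation}

Let $J$ be the set of bubbles centered in $B_{3r}$. Their cores lie in $B_{4r}$, so $\sum_Jq_j\le CM(r)\le Ct_0r^\alpha$. In particular $\eps_j\le Cq_jd^s$ for $j\in J$. By \eqref{one}, the other bubbles contribute at most $Ct_0$ to $\sigma$ on $B_{2r}$. So \eqref{lam} and \eqref{small} give
\begin{equation}\label{small2}
\int_{B_{2r}}\sigma(V_0+\lambda\sigma)\le(C\varrho^s+\delta)\,d^sM(r).
\end{equation}

Call $t\in[r,2r]$ \emph{good} if $\sigma\le\varrho d^s$ on $\partial B_t$. With $t_j=|x_j-x_i|$, we have $\sigma\le Ct_0+C\sum_Jq_j|t-t_j|^{-\alpha}$ on $\partial B_t$. Remove the intervals $|t-t_j|\le r/(10k)$. On what remains of $[r,2r]$, the mean of this bound is at most $C\Upsilon_kt_0=C\varrho^2d^s$. So the closed set $\mathcal G$ of good radii has measure at least $r/2$. Define
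\[
\chi(t)=\frac{|\mathcal G\cap(t,\infty)|}{|\mathcal G|},\qquad X(x)=\chi(|x-x_i|)\,(x-x'),\qquad x'=x_i+r\frac{x_i-o}{|x_i-o|}.
\]
Then $|DX|\le C$. The function $\chi$ is constant on each shell free of good spheres, and no core meets a good sphere. So \eqref{poh} applies. If $x_j\in B_{2r}$ and $|x_j-o|=R$, then
\[
2(x_j-x')\cdot(x_j-o)\le9r^2+R^2-(R+r)^2<0 .
\]
Stationarity therefore gives $F_X\le0$.

We now estimate the right side of \eqref{poh}. Let $x\in\operatorname{supp}X$. The points $y$ in the same shell as $x$ contribute at most $Cd^{-\alpha}M(2r)\le Ct_0$ to $\int|K(x,y)g(y)|\,dy$. For any other $y$, let $\bar x$ be the radial projection of $x$ on the first good sphere met in going from $|x-x_i|$ to $|y-x_i|$. Then $|\bar x-y|\le2|x-y|$, so $|K(x,y)|\le CG(\bar x,y)$. There are at most two such points $\bar x$, and $G|g|(\bar x)\le C\varrho d^s$. Thus
\[
\Big|\iint Kgg\Big|\le C\varrho\,d^sM(r).
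\]
Next, $\mathcal Lb=\frac\alpha2\chi b+O(\varrho d^s)$ off the good spheres. On them, $|\mathcal Lb|\le Cd^s$ and $|g|\le C\sigma$. Moreover $g\ge-C\sigma$ everywhere, because $g>0$ on the cores, $f$ is increasing, and $w\ge-\delta V_0$. With \eqref{small}, this gives
\[
\int g\,\mathcal Lb\ge(c-C\varrho^s)\,d^sM(r).
\]
By \eqref{small2}, $F_X>0$ when $\varrho$ and $\Xi$ are small. This contradiction proves \eqref{cluster}.

We also claim that \emph{for each $m\ge1$, $\Xi$ is bounded away from zero on stationary configurations with $m$ bubbles}. Suppose that $\Xi\to0$ along a sequence. By \eqref{cluster}, all $d_i\to0$. Assume that $i=1$ maximizes $q_id_i^{-\alpha-s}$. At a point of $B(x_1,d_1/2)$ whose distance from all the centers is at least $c_md_1$, \eqref{G1} gives
\[
V_j\le C_m\,q_jd_j^{-\alpha-s}d_1^s\quad\text{for all }j.
\]
So \eqref{cluster} implies $q_1\ge c_md_1^{\alpha+s}$.

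Rescale by $d_1$ around $x_1$, and divide the charges by $q_1$. Keep the bubbles which converge to an interior point $y_i$ of the half-space with a charge $a_i>0$. They are large for a suitable $a$, hence isolated, and they satisfy \eqref{amp} and \eqref{force}. Near the $y_i$, the field of any other bubble tends to zero if its rescaled center stays bounded. Otherwise it tends to a multiple of $t^s$, by (B2), and so does the rescaled $b$. Hence, for some $\beta\in\R$, the limit is a critical point of
\[
\beta\sum_ia_i\,t(y_i)^s+\frac12\sum_ia_i^2H_+(y_i,y_i)-\sum_{i<j}a_ia_jG_+(y_i,y_j).
\]
The last two sums are invariant under the dilations $(y_i,a_i)\mapsto(ry_i,r^{\alpha/2}a_i)$ about a boundary point. This forces $\beta=0$. But then translation away from the boundary has a strictly negative derivative, a contradiction.

\step{10}{There is an essential family with a small energy barrier.}
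Let $k=2^n$ be large, and put
\[
\eta=k^{1-N+s/2},\qquad\ell=A/k,
\]
where $A$ is a constant chosen below. Fix a smooth triangulation of $\partial\Om$ and a generic piecewise linear map $\pi:\partial\Om\to\R^{N-2}$, constant if $N=2$. Each fibre of $\pi$ is covered by $C/\ell$ balls of radius $\ell/8$.

For $y\in(\partial\Om)^k$ and $q>0$, consider the configuration with centers $y_i+\ell\nabla d(y_i)$ and all charges equal to $q$. Let $\mathcal M$ be the manifold of those $(y,q)$ for which $\Xi<\eta$. Let $\mathcal M_0\subset\mathcal M$ be defined by $\pi(y_1)=\dots=\pi(y_k)$. We pair these configurations with a fixed $b\in\mathcal K$.

On $\mathcal M_0$, by the Cauchy--Schwarz inequality, at least $(cA-1)k$ ordered pairs of distinct centers are within distance $\ell/2$. Each such pair has $Q_{ij}\ge cq^2\ell^{-\alpha}$. We fix $A$ so that $Q\ge4P$. By \eqref{sizes}, $\Lambda^2\le Ck\ell^NP$. So \eqref{F} gives
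\begin{equation}\label{top}
F\le C\Lambda-\tfrac14\Xi\le C\sqrt{k^{1-N}\Xi}-\tfrac14\Xi\le C_0k^{1-N}\quad\text{on }\mathcal M_0 .
\end{equation}
Where $F\ge\epsilon>0$, we therefore have $\Xi\le\eta/2$, and $q$ is bounded below. So $\mathcal M_0\cap\{F\ge\epsilon\}$ is compact.

We claim that there is $\epsilon_*=\epsilon_*(k)>0$ with the following property. \emph{No continuous deformation of $\mathcal M_0$ which commutes with permutations, does not increase $F$, and keeps the centers outside $B(o,R)$ can end in $\{F\le2\epsilon_*\}$.}

Index the bubbles by the words $i=i_1\dots i_n$ in $\{\pm1\}$. Let $\mathbb S$ be the product of $k-1$ unit spheres $S^{N-1}$, indexed by the words of length less than $n$. For $\mathbf e\in\mathbb S$ and a fixed $r<\min\{1,R\}/4$, put
\[
O_i(\mathbf e)=\sum_{m=1}^nr^m\,i_m\,\mathbf e_{i_1\dots i_{m-1}} .
\]
These points have norm less than $R/2$ and mutual distances at least $r^n$. The automorphism group of the binary tree, of order $2^{k-1}$, acts freely on $\mathbb S$ and permutes them.

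Suppose that the centers of a configuration have mutual distances at least $r^n$, and that $\Lambda+P=\varsigma$ is small in terms of $k$. By \eqref{G1}, $Q\le C_k\Lambda^2$. So \eqref{F} gives $F\ge c\varsigma$ for every $b\in\mathcal B_0$. We fix such a $\varsigma$ and put $3\epsilon_*=c\varsigma$.

Choose a unit vector $e$ such that the ray $\{o+te:t>0\}$ is transversal to the hypersurface $\{d=\ell\}$. The number of crossings is odd. At each time of a deformation, consider on $\mathcal M\times\mathbb S\times(0,\infty)$ the system
\begin{equation}\label{sys}
\pi(y_1)=\dots=\pi(y_k),\qquad x_i=o+te+O_i(\mathbf e)\ \text{ for all }i,\qquad\Lambda+P=\varsigma .
\end{equation}
Here $x_i,\Lambda,P$ refer to the deformed configuration. They are extended continuously and equivariantly from $\mathcal M_0$ to $\mathcal M$. The number of equations, $(k-1)(N-2)+kN+1$, equals the dimension $(2k-1)(N-1)+2$. So \eqref{sys} describes the zeros of a section of a vector bundle over the quotient manifold, whose rank equals the dimension. At a zero, $F\ge3\epsilon_*$ and $R/2\le t\le\operatorname{diam}\Om$. The zeros thus stay in a compact set, and their number modulo $2$ is constant in time. It remains to show that it is odd at time zero.

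At time zero the last equation determines $q$, and does so transversally. The count for the remaining system is unchanged if we deform $\pi$, decrease $r$, or move the hypersurface slightly. We may therefore assume that near each crossing the hypersurface is flat, and that $\pi$ is the linear projection along a unit tangent vector $e'$. For small $r$, every solution has all its points near a single crossing. The equations then say that all the differences $O_i-O_j$ are parallel to $e'$. Starting from the longest words, we find that every component of $\mathbf e$ is $\pm e'$, and then that $o+te$ is the crossing point. These $2^{k-1}$ solutions form one orbit. The same elimination, applied to the linearized system, shows that they are nondegenerate. So each crossing counts once, and the claim follows.

\step{11}{Completion of the proof.}
Let $k=2^n$ be large and $\beta=k^{-s/4}$. For small $\theta>0$, consider the compact set $\mathcal C_\theta$ of pairs $(b,z)$ with
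\[
b\in\mathcal B_0,\qquad\Xi\le2\eta,\qquad q_i\ge\theta,\qquad|x_i-o|\ge R,\qquad\epsilon_*\le F\le C_0k^{1-N}.
\]
It contains $\mathcal M_0\cap\{F\ge\epsilon_*\}$. On it $\E(b)\le c_*+C\eta$, by \eqref{F}, so $b\notin\partial\mathcal B_0$.

We claim that $\mathcal C_\theta$ contains a point where $\partial_bF=0$ and \eqref{bal} holds, with $0\le\tau\le\beta$, with $\tau=0$ if $\Xi<\eta$, and with $\kappa_i=0$ unless $q_i=\theta$. Suppose not. The differentials of the functions $q_i$ and $|x_i-o|$ are independent. So, by Gordan's alternative, at each point of $\mathcal C_\theta$ there is a direction which
\begin{itemize}
\item strictly decreases $F$, and also $F+\beta\Xi$ if $\Xi\ge\eta$;
\item strictly increases $q_i$ if $q_i=\theta$, and $|x_i-o|$ if $|x_i-o|=R$.
\end{itemize}
Patch these directions by a partition of unity, average over permutations, and cut the field off between the levels $2\epsilon_*$ and $\epsilon_*$. Along the flow starting from $\mathcal M_0$ we have $\Xi\le\eta+C_0k^{1-N}/\beta<2\eta$. So the points that move stay in $\mathcal C_\theta$, and they reach $\{F\le2\epsilon_*\}$ in bounded time. This contradicts Step 10.

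The point just found is balanced, since $\beta\le\eta^{s/(4N)}$. If it had $\Xi\ge\eta$, then \eqref{ridge} with $\gamma\le1/2$ and \eqref{low} would give
\[
F\ge c_\gamma\,\eta\,k^{-2\gamma(N+1)}-C\eta^{1+\vartheta}.
\]
Here $\vartheta$ does not depend on $\gamma$. For $\gamma$ small and $k$ large, the right side exceeds $C_0k^{1-N}$, which is impossible. Hence $\Xi<\eta$ and $\tau=0$.

Now let $\theta\to0$ along a sequence, with $k$ fixed. Not all the charges tend to zero. Otherwise $\Lambda\to0$, so that $\Xi\to0$ by \eqref{ridge}, and $r_b=\sum_ac_{0a}\zeta_{0a}\to0$ by \eqref{loc}. The limit of $b$ would be a solution in $\mathcal B_0$ with energy at least $c_*+\epsilon_*$, which Step 2 excludes.

Let $z'$ be the limit of those bubbles whose charges do not tend to zero, and let $m_k\ge1$ be their number. For the other bubbles, $V_i\to0$ almost everywhere and $\zeta_{ia}\to0$ in $L^1$. The functions $u$ are bounded in $\dot H^s(\Om)$. Their weak limit solves \eqref{proj} for $z'$ and satisfies $|u-W|\le C\eta^\vartheta T$. By uniqueness, it is the solution attached to $z'$ in Step 4. Formula \eqref{dF} passes to the limit, so $z'$ is stationary. By \eqref{cluster}, its bubbles satisfy
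\[
d_i^{N+2s}\le C\Upsilon_k\eta\le Ck^{\max\{-2s,\,1-N\}+s/2}\log k\longrightarrow0 .
\]
For large $k$, none of them touches $\partial B(o,R)$. So all $\kappa_i'$ vanish, and with them all $c_{ia}$, $i\ge1$. The identity $\sum_ac_{0a}\zeta_{0a}=r_b$ also passes to the limit. Therefore $u$ solves \eqref{pb}.

Put $u_n=-u$. It is negative on the cores. It is positive somewhere, because $\int V_0|u_n-b|\le C\eta$. Since $\Xi\le\eta\to0$, the second claim of Step 9 gives $m_k\to\infty$. So, by \eqref{F},
\[
\E(u_n)=c_*+m_kS+o(1)\longrightarrow\infty .
\]
Finally, the bubbles approach $\partial\Om$. By \eqref{w} and \eqref{tail}, on each compact subset of $\Om$ we have $|u_n-b|\le C\sigma\le C\eta$. Since $\E(b)\le c_*+C\eta$, a subsequence of these functions $b$ converges uniformly to an element of $\mathcal K$. This proves both theorems. \qed

\begin{thebibliography}{DMPP11}

\bibitem[BC88]{BC88} A.~Bahri, J.-M.~Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, \emph{Comm. Pure Appl. Math.} 41 (1988).

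\bibitem[BE91]{BE91} G.~Bianchi, H.~Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991).

\bibitem[Bog97]{Bog97} K.~Bogdan, The boundary Harnack principle for the fractional Laplacian, \emph{Studia Math.} 123 (1997).

\bibitem[BN83]{BN83} H.~Brezis, L.~Nirenberg, Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents, \emph{Comm. Pure Appl. Math.} 36 (1983).

\bibitem[CS98]{CS98} Z.-Q.~Chen, R.~Song, Estimates on Green functions and Poisson kernels for symmetric stable processes, \emph{Math. Ann.} 312 (1998).

\bibitem[CW05]{CW05} M.~Clapp, T.~Weth, Multiple solutions for the Brezis--Nirenberg problem, \emph{Adv. Differential Equations} 10 (2005).

\bibitem[DDS13]{DDS13} J.~D\'avila, M.~del Pino, Y.~Sire, Nondegeneracy of the bubble in the critical case for nonlocal equations, \emph{Proc. Amer. Math. Soc.} 141 (2013).

\bibitem[DMPP11]{DMPP11} M.~del Pino, M.~Musso, F.~Pacard, A.~Pistoia, Large energy entire solutions for the Yamabe equation, \emph{J. Differential Equations} 251 (2011).

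\bibitem[DS02]{DS02} G.~Devillanova, S.~Solimini, Concentration estimates and multiple solutions to elliptic problems at critical growth, \emph{Adv. Differential Equations} 7 (2002).

\bibitem[FJ87]{FJ87} D.~Fortunato, E.~Jannelli, Infinitely many solutions for some nonlinear elliptic problems in symmetrical domains, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 105 (1987).

\bibitem[Gro03]{Gro03} M.~Gromov, Isoperimetry of waists and concentration of maps, \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem[GLPY18]{GLPY18} Y.~Guo, B.~Li, A.~Pistoia, S.~Yan, Infinitely many non-radial solutions to a critical equation on annulus, arXiv:1804.01687.

\bibitem[KV99]{KV99} N.~J.~Kalton, I.~E.~Verbitsky, Nonlinear equations and weighted norm inequalities, \emph{Trans. Amer. Math. Soc.} 351 (1999).

\bibitem[LVWW25]{LVWW25} F.~Li, G.~Vaira, J.~Wei, Y.~Wu, On Brezis--Nirenberg problems: open questions and new results in dimension six, arXiv:2509.19863.

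\bibitem[Mem11]{Mem11} Y.~Memarian, On Gromov's waist of the sphere theorem, \emph{J. Topol. Anal.} 3 (2011).

\bibitem[PP15]{PP15} G.~Palatucci, A.~Pisante, A global compactness type result for Palais--Smale sequences in fractional Sobolev spaces, \emph{Nonlinear Anal.} 117 (2015).

\bibitem[ROS14]{ROS14} X.~Ros-Oton, J.~Serra, The Dirichlet problem for the fractional Laplacian: regularity up to the boundary, \emph{J. Math. Pures Appl.} 101 (2014).

\bibitem[SV15]{SV15} R.~Servadei, E.~Valdinoci, The Brezis--Nirenberg result for the fractional Laplacian, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem[Str84]{Str84} M.~Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, \emph{Math. Z.} 187 (1984).

\bibitem[SWY25]{SWY25} L.~Sun, J.~Wei, W.~Yang, On Brezis' first open problem: a complete solution, arXiv:2503.06904.

\bibitem[WY10]{WY10} J.~Wei, S.~Yan, Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$, \emph{J. Funct. Anal.} 258 (2010).

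\bibitem[YYY15]{YYY15} S.~Yan, J.~Yang, X.~Yu, Equations involving fractional Laplacian operator: compactness and application, \emph{J. Funct. Anal.} 269 (2015).

\bibitem[Zha86]{Zha86} Z.~Zhao, Green function for Schr\"odinger operator and conditioned Feynman--Kac gauge, \emph{J. Math. Anal. Appl.} 116 (1986).

\end{thebibliography}

\end{document}
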